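\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oc}{\overline{\Omega}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\setone}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
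\numberwithin{equation}{section}

\title[Boundary Regularity and Sobolev Extension]{H\"older Regularity of Elliptic and Parabolic Boundary Value Problems is Equivalent to Sobolev Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the bounded domains $\Omega\subset\R^N$ on which the De~Giorgi--Nash estimate, with the natural exponents, holds up to the boundary for Neumann and mixed boundary conditions. If the Dirichlet part is empty or uniformly fat, this is the case if and only if Sobolev functions can be extended from $\Omega$ to $\R^N$ for every exponent in $[2,N]$. For Neumann conditions it is also equivalent to two-sided Gaussian bounds for the heat kernel. On all these domains, Robin problems with bounded measurable coefficients have H\"older continuous solutions and generate holomorphic semigroups on spaces of continuous functions. No exponent in $(2,N]$ can be left out.
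\end{abstract}

\maketitle

\section{Introduction}
This article determines the domains on which the theorem of De~Giorgi and Nash remains true up to the boundary. They turn out to be the domains from which Sobolev functions can be extended, provided that this is possible for all exponents between $2$ and the dimension.

Let $\Omega\subset\R^N$ be a bounded domain, let $D\subset\partial\Omega$ be closed, and let
\begin{equation}\label{eq:L}
 Lu=-\Div(a\nabla u+bu)+c\cdot\nabla u+du
\end{equation}
be strictly elliptic with real, bounded, measurable coefficients. The problems we have in mind are, formally,
\begin{equation}\label{eq:formal}
 \left\{\begin{aligned}
  Lu&=f_0-\Div f&&\text{on }\Omega,\\
  u&=0&&\text{on }D,\\
  (a\nabla u+bu)\cdot\nu+\beta u&=g+f\cdot\nu&&\text{on }\partial\Omega\setminus D,
 \end{aligned}\right.
\end{equation}
and the evolution equation $\dot u=-Lu$ with the corresponding homogeneous boundary conditions.

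If $\Omega$ is a Lipschitz domain and $D=\emptyset$, then solutions of \eqref{eq:formal} are H\"older continuous, and the evolution equation is governed by a holomorphic semigroup on $\mathrm C(\Oc)$. Nittka \cite{Nit} proved this by reflecting solutions across the boundary; see also \cite{GR}. The geometric assumptions have since been relaxed. Ter Elst and Rehberg \cite{tER} need Lipschitz charts only near the Neumann part. B\"ohnlein, Ciani and Egert \cite{BCE} replace the charts by local uniformity, and describe this as the most general framework known to them. Robin problems on uniform domains are treated in \cite{DDEMM,WYY}, and two-sided Gaussian bounds on uniform and inner uniform domains in \cite{GS,Mur}. All these conditions are sufficient ones.

Other parts of the theory, for instance the $W^{1,p}$-estimates in \cite{HJKR}, are built on the mere existence of Sobolev extension operators. Such an operator extends functions and not solutions, and it need not be local. It yields Sobolev inequalities and hence boundedness of solutions, but it gives no obvious control of their oscillation. We show that it nevertheless is the exact condition. Assume that $D$ is empty or uniformly fat. By Theorems~\ref{thm:main} and~\ref{thm:gauss} the following assertions are equivalent.
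\begin{enumerate}[(1)]
\item For every $p\in[2,N]$, each function in $W^{1,p}_D(\Omega)$ has an extension in $W^{1,p}_D(\R^N)$.
\item For every $L$ and all small $\gamma>0$, solutions of \eqref{eq:formal} belong to $\mathrm C^{0,\gamma}(\Oc)$, with an estimate, if $f_0\in L^{N/(2-\gamma)}$, $f\in L^{N/(1-\gamma)}$ and $g$ has the corresponding integrability.
\item For one $\gamma\in(0,1)$, the resolvent of the Laplacian is bounded from $L^{N/(2-\gamma)}(\Omega)$ to the functions in $\mathrm C^{0,\gamma}(\Oc)$ that vanish on $D$.
\item (If $D=\emptyset$.) The Neumann heat kernel has Gaussian upper and lower bounds.
\end{enumerate}
Under these conditions the parabolic problem is well-posed in the space of continuous functions vanishing on $D$, and the semigroup is holomorphic (Theorem~\ref{thm:semigroup}). Example~\ref{ex:sharp} shows that solutions can be discontinuous if (1) fails for just one exponent, which may be any number in $(2,N]$.

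After fixing the notation in Section~\ref{sec:prelim}, we prove in Section~\ref{sec:ext} the geometric result on which everything rests, Theorem~\ref{thm:geometry}: extendability for all exponents in $[p,N]$ is equivalent to a volume bound together with a scale invariant Poincar\'e inequality for the exponent $p$. For $D=\emptyset$ it is known that these two properties imply extendability \cite{BS,HKT,GIZ}. The converse is known for $p\ge N$, see \cite{Kos} and \cite[Theorem~1.11]{GIZ}, and it is false for a single exponent $p<N$, see \cite[Remark~5.2]{BS}. Our idea is a continuity argument in the exponent. The set of exponents for which the Poincar\'e inequality holds is open by a theorem of Keith and Zhong \cite{KZ}. We show by a blow-up argument that it is also closed within the set of extension exponents. The blow-up uses a dimension estimate akin to the one of Garc\'ia-Bravo, Rajala and Takanen \cite{GRT} for two-sided boundary points.

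Sections~\ref{sec:elliptic} and~\ref{sec:parabolic} contain the elliptic and the parabolic results. Once the Poincar\'e inequality is available, the regularity proofs follow the classical lines of Moser and Campanato, and the Gaussian bounds come from Sturm's theorem \cite{Stu}.

We restrict ourselves to bounded domains and real coefficients, and we do not discuss dynamic boundary conditions. Fatness is required of all of $D$, whereas \cite{BCE} asks for slightly less away from the Neumann part. What we characterize is the H\"older estimate with the natural exponents. Mere continuity is a weaker property, for which we do not obtain a necessary condition.

\section{Preliminaries}\label{sec:prelim}
Throughout, $\Omega\subset\R^N$, $N\ge2$, is bounded, open and connected, and $D\subset\partial\Omega$ is closed. We write $\Omega(x,r)=\Omega\cap B(x,r)$ and $d_D(x)=\dist(x,D)$, with $d_D=\infty$ if $D=\emptyset$. The uncentered maximal operator on $\R^N$ is denoted by $\mathcal M$. The letter $C$ stands for constants that may change from line to line.

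Let $\Lip_D$ be the space of compactly supported Lipschitz functions on $\R^N$ that vanish on $D$, and let $W^{1,p}_D(\R^N)$ be its closure in $W^{1,p}(\R^N)$. By $W^{1,p}_D(\Omega)$ we denote the closure of the set of functions in $W^{1,p}(\Omega)$ that vanish near $D$, and $H^1_D(\Omega)=W^{1,2}_D(\Omega)$. These spaces contain the restrictions of $\Lip_D$. They are stable under multiplication by Lipschitz functions and under composition with Lipschitz functions that vanish at $0$. (If one prefers to define $W^{1,p}_D(\Omega)$ as the closure of $\Lip_D$, all proofs remain the same.)

Our standing assumption on $D$ is that there is $p_D\in[1,2)$ such that
\begin{equation}\label{eq:fat}
 \|w\|_{L^{p_D}(B(x,r))}\le Cr\|\nabla w\|_{L^{p_D}(B(x,r))}\qquad(x\in D,\ r\le1,\ w\in\Lip_D).
\end{equation}
For $D=\emptyset$ we take $p_D=1$. By results of Maz'ya \cite{Maz} and Lewis \cite{Lew}, \eqref{eq:fat} holds if $D$ is locally uniformly $2$-fat, for example if $D$ is Ahlfors regular of dimension larger than $N-2$.

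\begin{notation}
For $p\in(1,\infty)$ we consider the following conditions, in which $x\in\Oc$ is arbitrary.
\begin{enumerate}
\item[$(\mathrm E_p)$] The restriction map from $W^{1,p}_D(\R^N)$ to $W^{1,p}_D(\Omega)$ is surjective.
\item[$(\mathrm V)$] $|\Omega(x,r)|\ge C^{-1}r^N$ whenever $r\le\min\{1,d_D(x)\}$.
\item[$(\mathrm P_p)$] There are $C$, $\lambda\ge1$ and $r_0>0$ such that for $u\in W^{1,p}_D(\Omega)$ and $r\le r_0$ there is a number $m$, equal to $0$ if $d_D(x)<r$, with
\[
 \|u-m\|_{L^p(\Omega(x,r))}\le Cr\|\nabla u\|_{L^p(\Omega(x,\lambda r))}.
\]
\end{enumerate}
We also need a weak form of $(\mathrm P_p)$. Put
\[
 G_p(u;x,r)=\Bigl(r^{p-N}\int_{\Omega(x,r)}|\nabla u|^p\Bigr)^{1/p}.
\]
We call $u$ \emph{$\kappa$-split at $(x,r)$} if $|\{u\ge1\}\cap\Omega(x,r)|\ge\kappa r^N$ and if, in addition, $|\{u\le0\}\cap\Omega(x,r)|\ge\kappa r^N$ or $d_D(x)<r$. Let $\mathcal F$ be $\Lip_D$ or $W^{1,p}_D(\Omega)$.
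\begin{enumerate}
\item[$(\mathrm S_p)$] For every $\kappa>0$ there are $\lambda\ge1$ and $\delta,r_0>0$ such that $G_p(u;x,\lambda r)\ge\delta$ whenever $r\le r_0$ and $u\in\mathcal F$ is $\kappa$-split at $(x,r)$.
\end{enumerate}
Unless we say otherwise, $(\mathrm S_p)$ refers to $\mathcal F=\Lip_D$.
\end{notation}

Under $(\mathrm E_p)$, the space $\Lip_D$ is dense in $W^{1,p}_D(\Omega)$, and by the open mapping theorem extensions can be chosen with comparable norm. We do not assume that they are linear, local, or uniform in $p$. Clearly $(\mathrm P_p)$ implies $(\mathrm S_p)$ for both classes, and $(\mathrm S_p)$ implies $(\mathrm S_q)$ for $q>p$.

The Poincar\'e inequality on balls and \eqref{eq:fat} give the following counterpart of $(\mathrm S_p)$ in the whole space. If $p\ge p_D$, $r\le\frac13$ and $w\in W^{1,p}_D(\R^N)$ is $\kappa$-split at $(x,r)$, then
\begin{equation}\label{eq:whole}
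 \int_{B(x,3r)}|\nabla w|^{p_D}\ge C_\kappa^{-1}r^{N-p_D}.
\end{equation}

Let $X$ be a metric space with a measure $\mu$. One says that $X$ admits a $(1,p)$-Poincar\'e inequality if
\[
 \frac1{\mu(B)}\int_B|h-h_B|\dx\mu\le Cr\Bigl(\frac1{\mu(\lambda B)}\int_{\lambda B}(\Lip h)^p\dx\mu\Bigr)^{1/p}
\]
for all balls $B$ of radius $r$ and all Lipschitz functions $h$. Here $h_B$ is the mean value and $\Lip h$ the pointwise Lipschitz constant. If $X$ is compact and connected and $\mu$ is doubling, it suffices to check this for small balls, as one sees by chaining the balls of a finite cover.

\begin{theorem}[Keith and Zhong \cite{KZ}]\label{thm:KZ}
If a complete metric space with a doubling Borel measure admits a $(1,p)$-Poincar\'e inequality for some $p>1$, then it admits a $(1,q)$-Poincar\'e inequality for some $q\in(1,p)$.
\end{theorem}

\section{Extension and Poincar\'e Inequalities}\label{sec:ext}
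\subsection{Volume bounds and medians}
The first lemma is a local version of an argument of Haj\l asz, Koskela and Tuominen \cite{HKT}. Put $r_*=\min\{\frac13,\frac14\diam\Omega\}$. For $x\in\Omega$ the function $r\mapsto|\Omega(x,r)|$ is continuous and strictly increasing on $(0,r_*]$, because $\Omega$ is connected. Given $x$ and $r$ we can thus define $r_j$ by $|\Omega(x,r_j)|=2^{-j}|\Omega(x,r)|$.

\begin{lemma}\label{lem:volume}
Assume that there is $\theta\in(0,1/N]$ such that
\begin{equation}\label{eq:halving}
 r_1-r_2\le Cr^{1-N\theta}|\Omega(x,r)|^\theta
\end{equation}
for all $x\in\Omega$ and $r\le\min\{r_*,d_D(x)/2\}$. Then $(\mathrm V)$ holds. In particular, $(\mathrm E_p)$ for some $p\in(1,N]$ implies $(\mathrm V)$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:halving} to the radii $r,r_1,r_2,\dots$ and summing, we obtain $r_1\le Cr^{1-N\theta}|\Omega(x,r)|^\theta$. This gives $|\Omega(x,r)|\ge C^{-1}r^N$ if $r_1\ge r/10$. Otherwise pick $x'\in\Omega$ with $|x-x'|=r_1+r/5$ and put $r'=2r_1+r/5$. Then $r'\le d_D(x')/2$ and
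\[
 B(x,r_1)\subset B(x',r')\setminus B(x',r'/2),\qquad B(x',r')\subset B(x,r).
\]
Hence $|\Omega(x',r'/2)|\le|\Omega(x,r_1)|$, and so $|\Omega(x',r'/2)|\le\frac12|\Omega(x',r')|$. The first case applies to $(x',r')$ and yields the same bound. Condition $(\mathrm V)$ follows after adjusting the constant.

Now assume $(\mathrm E_p)$, and let $\theta=1/(2N)$ and $1/t=1/p-\theta$. Let $v\in\Lip_D$ be the radial function that equals $1$ on $B(x,r_2)$, vanishes outside $B(x,r_1)$ and is affine in between. The Sobolev--Poincar\'e inequality on $B(x,r)$, applied to an extension of $v|_\Omega$ of comparable norm, gives
\[
 |\Omega(x,r)|^{1/t}\le Cr^{1-N\theta}(r_1-r_2)^{-1}|\Omega(x,r)|^{1/p}.
\]
This is \eqref{eq:halving}.
\end{proof}

If $r\le d_D(x)$, let $m(u;x,r)$ be any median of $u$ on $\Omega(x,r)$. If $r>d_D(x)$, put $m(u;x,r)=0$. Under $(\mathrm V)$ we have, for $r\le1$,
\begin{equation}\label{eq:median}
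 |m(u;x,r)|\le Cr^{-N}\|u\|_{L^1(\Omega(x,r))}.
\end{equation}

\begin{lemma}\label{lem:tele}
Assume $(\mathrm V)$, and $(\mathrm S_p)$ for the class $\mathcal F$. There are $\lambda\ge1$ and $r_0\in(0,1]$ such that the following holds for $u\in\mathcal F$, $x\in\Oc$ and $r\le r_0$.
\begin{enumerate}[(i)]
\item If $y\in\Oc$, $|x-y|\le r$ and $r/2\le r'\le r$, then
\[
 |m(u;x,r)-m(u;y,r')|\le CG_p(u;x,\lambda r).
\]
\item If $x\in\Omega$ is a Lebesgue point of $u$, or if $u\in\Lip_D$, then
\[
 |u(x)-m(u;x,r)|\le C\sum_{k\ge0}G_p(u;x,\lambda2^{-k}r).
\]
\item The inequality in $(\mathrm P_p)$ holds with $m=m(u;x,r)$.
\item Let $\sigma$ be a measure on $\Oc$ with $\sigma(B(y,\rho))\le C\rho^s$ for all balls, where $s>N-p$. If $t\ge1$, $s/t>N/p-1$ and $u\in\Lip_D$, then
\[
 \|u-m(u;x,r)\|_{L^t(B(x,r),\sigma)}\le Cr^{s/t}G_p(u;x,\lambda r).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n_1<n_2$ be the two numbers in (i). By $(\mathrm V)$ there is a fixed $\kappa>0$ such that for each $i$ either both $\{u\ge n_i\}$ and $\{u\le n_i\}$ meet $\Omega(x,2r)$ in measure at least $\kappa(2r)^N$, or $n_i=0$ and $d_D(x)<2r$. If $n_2>0$, then $(u-n_1^+)^+/(n_2-n_1^+)$ belongs to $\mathcal F$ and is $\kappa$-split at $(x,2r)$. So $n_2-n_1^+\le CG_p(u;x,\lambda r)$ for a suitable $\lambda$. If $n_1<0$, the same argument for $-u$ bounds $\min\{n_2,0\}-n_1$. This proves (i). Assertion (ii) follows because $m(u;x,2^{-k}r)\to u(x)$.

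For (iv) we may assume $t\ge p$, by H\"older's inequality. Minkowski's inequality gives
\[
 \|G_p(u;\cdot,\rho)\|_{L^t(B(x,r),\sigma)}\le C\rho^{1-N/p+s/t}\|\nabla u\|_{L^p(\Omega(x,r+\rho))}.
\]
The exponent of $\rho$ is positive. We sum over $\rho=\lambda2^{-k}r$, use (i) and (ii), and enlarge $\lambda$. For Lebesgue measure and $t=p$ the argument works for all $u\in\mathcal F$, and this is (iii).
\end{proof}

The spaces $W^{1,p}_D(\Omega)$ do not fit into Theorem~\ref{thm:KZ}, and $\Omega$ may be thin near $D$. We remove both obstacles by attaching a flat sheet along $D$.

\begin{lemma}\label{lem:open}
If $(\mathrm V)$ and $(\mathrm S_p)$ hold, then $(\mathrm S_q)$ holds for some $q\in(1,p)$.
\end{lemma}
\begin{proof}
If $D=\emptyset$, apply Theorem~\ref{thm:KZ} to $\Oc$ with Lebesgue measure on $\Omega$, using Lemma~\ref{lem:tele}(iii). Otherwise let $Q$ be a closed ball containing the $1$-neighborhood of $\Omega$, and put
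\[
 \Gamma=\{(x,d_D(x)):x\in\Oc\},\qquad X=\Gamma\cup(Q\times\{0\})\subset\R^{N+1}.
\]
We equip $X$ with the sum of the images of Lebesgue measure on $\Omega$ and on $Q$. Then $X$ is compact and connected, and by $(\mathrm V)$ small balls of radius $r$ have measure comparable to $r^N$. A Lipschitz function $h$ on $X$ is a pair $(u,v)$ of Lipschitz functions on $\Oc$ and $Q$ that agree on $D$. Almost everywhere, $|\nabla u|$ and $|\nabla v|$ are bounded by $\sqrt2\Lip h$ on the respective sheet.

We check the $(1,p)$-Poincar\'e inequality on a small ball of radius $r$. If the ball misses $\Gamma$, this is the Euclidean inequality. So we may assume that its center is $(x,d_D(x))$. If $d_D(x)>2\lambda r$, the ball lies in $\Gamma$, and we apply Lemma~\ref{lem:tele}(iii) to $u$ times a cut-off function that equals $1$ on $B(x,\lambda r)$ and vanishes on $D$. If $d_D(x)\le2\lambda r$, we apply it with radius $3\lambda r$ and $m=0$ to $u-v$, which vanishes on $D$, and add the Euclidean inequality for $v$ on $B(x,3\lambda r)$. All integrals that occur are over subsets of a fixed multiple of the given ball.

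By Theorem~\ref{thm:KZ}, $X$ admits a $(1,q)$-Poincar\'e inequality for some $q<p$. Let $u\in\Lip_D$ be $\kappa$-split at $(x,r)$, and let $h=(u,0)$. In the ball of radius $3r$ about $(x,d_D(x))$, both $\{h\ge1\}$ and $\{h\le0\}$ have measure at least $C_\kappa^{-1}r^N$. Almost everywhere, $\Lip h\le|\nabla u|$ on $\Gamma$ and $\Lip h=0$ on $Q\times\{0\}$; on $D$ the latter holds because $\nabla u=0$ almost everywhere there. This gives $(\mathrm S_q)$.
\end{proof}

\begin{proposition}\label{prop:PtoE}
Conditions $(\mathrm V)$ and $(\mathrm P_p)$ imply $(\mathrm E_q)$ for every $q\in[p,\infty)$.
\end{proposition}
\begin{proof}
For $u\in W^{1,q}_D(\Omega)$ and $t\le q$ put $g_t=\bigl(\mathcal M(\setone_\Omega(|u|+|\nabla u|)^t)\bigr)^{1/t}$, and let $u=0$ on $D$. Suppose that $(\mathrm S_t)$ holds for a class containing $u$. Let each of $x$ and $y$ be a Lebesgue point in $\Omega$ or a point of $D$, and let $r=\min\{|x-y|,r_0\}$. Lemma~\ref{lem:tele} and \eqref{eq:median} give
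\begin{equation}\label{eq:pointwise}
 |u(x)-u(y)|\le C\sum_{k\ge0}2^{-k}r\Bigl(\inf_{B(x,2^{-k}r)}g_t+\inf_{B(y,2^{-k}r)}g_t\Bigr),
\end{equation}
and likewise $|u(x)|\le Cd_D(x)g_t(x)$.

We use this first with $t=p$, noting that $g_p\le g_q$. On $D\cup(\Omega\cap\{g_q\le\tau\})$, up to a null set, $u$ is $C\tau$-Lipschitz and bounded by $\tau$. So it agrees there with some $u_\tau\in\Lip_D$ satisfying $|u_\tau|+|\nabla u_\tau|\le C\tau$. Since $\tau^q|\{g_q>\tau\}|\to0$, we have $u_\tau\to u$ in $W^{1,q}(\Omega)$ as $\tau\to\infty$. Thus $\Lip_D$ is dense in $W^{1,q}_D(\Omega)$.

Now let $u\in\Lip_D$, and choose $t<p$ according to Lemma~\ref{lem:open}. Every polygonal path $\pi$ in $\R^N$ from $x$ to $y$ crosses the annuli $B(x,2^{-k}r)\setminus B(x,2^{-k-1}r)$ and the corresponding annuli about $y$. So \eqref{eq:pointwise} implies $|u(x)-u(y)|\le C_0\int_\pi g_t$. Define
\[
 w(z)=\inf\Bigl\{u(y)+C_0\int_\pi g_t:\ y\in\Omega\cup D,\ \pi\text{ joins }y\text{ to }z\Bigr\}.
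\]
Then $w=u$ on $\Omega\cup D$. Since $g_t$ is bounded, $w$ is Lipschitz, and $|\nabla w|\le Cg_t$ almost everywhere. The maximal theorem gives $\|\nabla w\|_q\le C\|u\|_{W^{1,q}(\Omega)}$. Multiplying by a fixed cut-off function we obtain an extension of $u|_\Omega$ in $\Lip_D$ of comparable norm. By density, $(\mathrm E_q)$ follows.
\end{proof}

\subsection{From extension to the Poincar\'e inequality}
The next proposition is the heart of the article. If $(\mathrm S_p)$ fails, a blow-up of $\Omega$ falls into two pieces. Extendability forces their interface to have dimension strictly below $N-p$. The pieces can then be separated at small cost for a slightly larger exponent too.

\begin{proposition}\label{prop:closed}
Let $p_D<p\le N$ and assume $(\mathrm E_p)$. If $p<N$, assume in addition that $(\mathrm S_q)$ holds for every $q>p$. Then $(\mathrm S_p)$ holds.
\end{proposition}
\begin{proof}
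By Lemma~\ref{lem:volume} we have $(\mathrm V)$. Suppose that $(\mathrm S_p)$ fails for some $\kappa$. Write $B_R=B(0,R)$.

\emph{Step 1: Blow-up.}
There are $x_n\in\Oc$ and $r_n\to0$ with the following property. For $\Omega_n=(\Omega-x_n)/r_n$ and $D_n=(D-x_n)/r_n$ there are functions $u_n\in\Lip_{D_n}$ that are $\kappa$-split at $(0,1)$ with respect to $(\Omega_n,D_n)$ and satisfy
\[
 \eps_n:=\int_{\Omega_n\cap B_n}|\nabla u_n|^p\to0.
\]
We pass to subsequences freely. In particular, the same alternative in the definition of being split holds for all $n$.

Choose integers $k_n\to\infty$ with $k_n^p\eps_n\to0$, and let $R_n=k_n^{1/(2N)}$. For some $i\in\{0,\dots,k_n-1\}$, the set of points in $\Omega_n\cap B_{R_n}$ with $i<k_nu_n<i+1$ has measure at most $|B_{R_n}|/k_n$. We replace $u_n$ by $\min\{(k_nu_n-i)^+,1\}$. Then $0\le u_n\le1$, the function $u_n$ is still $\kappa$-split, and for every $R$
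\[
 \int_{\Omega_n\cap B_R}|\nabla u_n|^p\to0,\qquad|\Omega_n\cap B_R\cap\{0<u_n<1\}|\to0.
\]
Let $\alpha$ and $\zeta$ be the weak$^*$ limits in $L^\infty(\R^N)$ of the indicator functions of $\Omega_n\cap\{u_n=1\}$ and $\Omega_n\cap\{u_n=0\}$. We may assume that $\dist(\cdot,D_n)$ converges locally uniformly to $\dist(\cdot,D_\infty)$ for a closed, possibly empty set $D_\infty$. Put
\[
 E=\supp\alpha,\qquad F=\supp\zeta\cup D_\infty,\qquad S=E\cap F.
\]
By $(\mathrm V)$,
\begin{equation}\label{eq:limitpoints}
 \text{every accumulation point of a sequence }y_n\in\Omega_n\text{ lies in }E\cup F.
\end{equation}
Let $\phi$ be Lipschitz with compact support. By $(\mathrm E_p)$ and scaling, $(u_n\phi)|_{\Omega_n}$ has an extension $w_n\in W^{1,p}_{D_n}(\R^N)$ with
\[
 \|\nabla w_n\|_p\le C\|\nabla(u_n\phi)\|_{L^p(\Omega_n)}+Cr_n\|\phi\|_p.
\]
Hence
\begin{equation}\label{eq:wn}
 \limsup_{n\to\infty}\int_{\R^N}|\nabla w_n|^p\le C\int_{\R^N}\alpha|\nabla\phi|^p.
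\end{equation}
If $\supp\phi\cap D_\infty=\emptyset$, the same is true with $1-u_n$ and $\zeta$ in place of $u_n$ and $\alpha$.

If $p=N$, we can take $\phi=1$ on $B_1$ with $\|\nabla\phi\|_N$ arbitrarily small. Since $w_n$ is then $\kappa$-split at $(0,1)$, \eqref{eq:wn} contradicts \eqref{eq:whole}. From now on let $p<N$.

\emph{Step 2: Both pieces are thick.}
Let $p^*=Np/(N-p)$. Sobolev's inequality for $w_n$ and \eqref{eq:wn} give
\[
 \Bigl(\int\alpha|\phi|^{p^*}\Bigr)^{1/p^*}\le C\Bigl(\int\alpha|\nabla\phi|^p\Bigr)^{1/p}.
\]
For a ball $B(y,\rho)$ let $Y_j$ be $\rho^{-N}$ times the integral of $\alpha$ over $B(y,(1+2^{-j})\rho/2)$. Radial cut-off functions yield $Y_{j+1}\le C2^{jp^*}Y_j^{p^*/p}$. So $Y_j\to0$ if $Y_0$ is below a fixed threshold, and this is impossible for $y\in E$. The same argument applies to $\zeta$. Thus
\begin{equation}\label{eq:thick}
 \begin{aligned}
 \int_{B(y,\rho)}\alpha&\ge C^{-1}\rho^N&&\text{for }y\in E,\ \rho>0,\\
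 \int_{B(y,\rho)}\zeta&\ge C^{-1}\rho^N&&\text{for }y\in F,\ 0<\rho\le\dist(y,D_\infty).
 \end{aligned}
\end{equation}

\emph{Step 3: The interface is small.}
We claim that
\begin{equation}\label{eq:aikawa}
 \int_{B(z,2R)}\dist(x,S)^{-p}\dx x\le CR^{N-p}\qquad(z\in S,\ R>0).
\end{equation}
The proof follows the idea of pointwise Hardy inequalities \cite{Haj}. Take $\phi=1$ on $B(z,6R)$ with $\int|\nabla\phi|^p\le CR^{N-p}$, and let $h$ be a weak accumulation point of $|\nabla w_n|^{p_D}$ in $L^{p/p_D}(\R^N)$. By \eqref{eq:wn}, $\int h^{p/p_D}\le CR^{N-p}$. Let $x\in B(z,2R)$ and $\dist(x,S)<\rho<2R$, and pick $y\in S\cap B(x,\rho)$. Then $B(y,\rho)\subset B(z,6R)$. By \eqref{eq:thick}, for large $n$ we have $w_n=1$ on a fixed proportion of $\Omega_n\cap B(y,\rho)$ of measure at least $C^{-1}\rho^N$. Moreover, either $w_n=0$ on such a set, or $B(y,\rho)$ meets $D_n$. So \eqref{eq:whole} gives $\int_{B(x,4\rho)}h\ge C^{-1}\rho^{N-p_D}$. Hence $\dist(x,S)^{-p_D}\le C\mathcal Mh(x)$, and \eqref{eq:aikawa} follows from the maximal theorem, since $p>p_D$.

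It is well known that a bound like \eqref{eq:aikawa} improves itself, compare \cite{KoZ}. We give a direct argument. Let $n_j$ be the cardinality of a maximal $2^{-j}R$-separated subset of $S\cap\overline B(z,R)$. The set of points in $B(z,2R)$ at distance less than $2^{-j}R$ from $S$ has measure at least $C^{-1}n_j(2^{-j}R)^N$. So \eqref{eq:aikawa} implies
\[
 \sum_{j\ge1}n_j2^{-j(N-p)}\le C_1
\]
with $C_1$ independent of $z$ and $R$. Fix an integer $J\ge4C_1$ and $q\in(p,N)$ with $q-p\le1/J$. For some $j\in\{1,\dots,J\}$ we have $n_j2^{-j(N-p)}\le\frac14$, and therefore $n_j(2^{-j}R)^{N-q}\le\frac12R^{N-q}$. We repeat this in each of the $n_j$ balls, and so on. It follows that every bounded part of $S$ can be covered by finitely many balls $\overline B(z_i,\rho_i)$ for which $\sum_i\rho_i^{N-q}$ is arbitrarily small.

\emph{Step 4: Cutting along the interface.}
Let $\lambda$ and $\delta$ be the constants in $(\mathrm S_q)$ for $\kappa/2$. Cover $S\cap\overline B_{2\lambda}$ as in Step~3, and put
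\[
 U=\bigcup_iB(z_i,2\rho_i),\qquad\psi(x)=\min\Bigl\{1,\ \min_i\bigl(\rho_i^{-1}|x-z_i|-2\bigr)^+\Bigr\}.
\]
If the cover is empty, then $\psi=1$. We have $\psi=0$ on $U$ and $\int|\nabla\psi|^q\le C\sum_i\rho_i^{N-q}$. So we can arrange that
\[
 \int|\nabla\psi|^q<\delta^q,\qquad|\{\psi<1\}|<\kappa/4.
\]
The compact sets $E'=(E\cap\overline B_{2\lambda})\setminus U$ and $F'=(F\cap\overline B_{2\lambda})\setminus U$ are disjoint. Let $\chi$ be a Lipschitz function that equals $1$ near $E'$ and $0$ near $F'$. Let $\eta$ be a Lipschitz function that equals $1$ on $B_\lambda$ and is supported in $B_{2\lambda}$. Put $v=\chi\psi\eta$.

For large $n$ the function $\chi$ vanishes on $(D_n\cap\overline B_{2\lambda})\setminus U$, so $v\in\Lip_{D_n}$. By \eqref{eq:limitpoints}, for large $n$ it is also locally constant, with value $0$ or $1$, near every point of $(\Omega_n\cap B_\lambda)\setminus U$. Hence $|\nabla v|\le|\nabla\psi|$ almost everywhere in $\Omega_n\cap B_\lambda$, and $G_q(v;0,\lambda)<\delta$ with respect to $\Omega_n$.

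On the other hand, $v=1$ on $E\cap B_1\cap\{\psi=1\}$ and $v=0$ on $F\cap B_1$. Therefore
\[
 \liminf_{n\to\infty}|\Omega_n\cap B_1\cap\{v=1\}|\ge\int_{B_1}\alpha-\frac\kappa4\ge\frac{3\kappa}4,\qquad
 \liminf_{n\to\infty}|\Omega_n\cap B_1\cap\{v=0\}|\ge\int_{B_1}\zeta.
\]
Either the last integral is at least $\kappa$, or $D_n$ meets $B_1$ for all $n$. So $v$ is $\kappa/2$-split at $(0,1)$ for large $n$. Scaling back, we obtain a contradiction to $(\mathrm S_q)$.
\end{proof}

The results of this section combine as follows.

\begin{theorem}\label{thm:geometry}
For $p_D<p\le N$ the following are equivalent.
\begin{enumerate}[(i)]
\item $(\mathrm E_q)$ holds for every $q\in[p,N]$.
\item $(\mathrm V)$ and $(\mathrm P_p)$ hold.
\item $(\mathrm E_q)$ holds for every $q\in[p,\infty)$.
\end{enumerate}
\end{theorem}
\begin{proof}
In view of Proposition~\ref{prop:PtoE} we only have to show that (i) implies (ii). Lemma~\ref{lem:volume} gives $(\mathrm V)$, and Proposition~\ref{prop:closed} gives $(\mathrm S_N)$. Let $p_0$ be the infimum of the $q\in[p,N]$ for which $(\mathrm S_q)$ holds. By Proposition~\ref{prop:closed}, $(\mathrm S_{p_0})$ holds. By Lemma~\ref{lem:open}, this forces $p_0=p$. Now Lemma~\ref{lem:tele}(iii) gives the inequality in $(\mathrm P_p)$ on $\Lip_D$, which is dense in $W^{1,p}_D(\Omega)$.
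\end{proof}

\section{Elliptic Problems}\label{sec:elliptic}
Let $L$ be as in \eqref{eq:L}, where $a(x)\xi\cdot\xi\ge C^{-1}|\xi|^2$. The matrix $a$ need not be symmetric. Let $\sigma$ be a Borel measure on $\partial\Omega$ with
\[
 \sigma(B(x,r))\le Cr^s\quad\text{for all balls},\qquad N-2<s\le N,
\]
and let $\beta\in L^\infty(\sigma)$ be real, of arbitrary sign. On a Lipschitz domain one takes the surface measure and $s=N-1$; the choice $\sigma=0$ is always possible. We use the bilinear forms
\begin{align*}
 \fa_0(u,v)&=\int_\Omega a\nabla u\cdot\nabla v,\\
 \fa(u,v)&=\fa_0(u,v)+\int_\Omega\bigl(u\,b\cdot\nabla v+v\,c\cdot\nabla u+duv\bigr)+\int_{\partial\Omega}\beta uv\dx\sigma
\end{align*}
on $H^1_D(\Omega)$. A solution of \eqref{eq:formal} is a function $u\in H^1_D(\Omega)$ with
\begin{equation}\label{eq:weak}
 \fa(u,v)=\int_\Omega(f_0v+f\cdot\nabla v)+\int_{\partial\Omega}gv\dx\sigma\qquad\text{for all }v\in H^1_D(\Omega).
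\end{equation}
We write $G=G_2$, and $\mathrm C^{0,\gamma}_D(\Oc)$ for the space of $\gamma$-H\"older continuous functions on $\Oc$ that vanish on $D$.

\subsection{H\"older regularity}
In this subsection we assume $(\mathrm V)$ and $(\mathrm P_2)$. Then $\Lip_D$ is dense in $H^1_D(\Omega)$ by Proposition~\ref{prop:PtoE}. By Lemma~\ref{lem:tele}(iv) and \eqref{eq:median}, functions in $H^1_D(\Omega)$ have traces in $L^t(\sigma)$ whenever $t\ge1$ and $s/t>N/2-1$, and that lemma extends to them with $p=2$. Covering $\Oc$ by balls of radius $r$, we find
\[
 \int|u|^2\dx\sigma\le Cr^{s-N}\bigl(\|u\|_2^2+r^2\|\nabla u\|_2^2\bigr)\qquad(r\le r_0).
\]
So $\fa$ is continuous and satisfies G\aa rding's inequality.

Let $H(x,r)$ be the space of $v\in H^1_D(\Omega)$ that vanish outside $B(x,r)$. By $(\mathrm V)$, such a function has $m(v;x,\Lambda r)=0$ for a fixed $\Lambda$ and small $r$. After decreasing $r_0$ we thus have, for $t$ as above,
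\begin{equation}\label{eq:sobolev}
 \|v\|_{L^t(\sigma)}\le Cr^{s/t+1-N/2}\|\nabla v\|_2\qquad(v\in H(x,r),\ r\le r_0).
\end{equation}
All of this applies as well to Lebesgue measure on $\Omega$, with $s=N$.

\begin{lemma}\label{lem:decay}
There is $\gamma_1>0$ with the following property. If $x\in\Oc$, $r\le r_0$ and $h\in H^1_D(\Omega)$ satisfies $\fa_0(h,v)=0$ for all $v\in H(x,r)$, then
\[
 G(h;x,\rho)\le C(\rho/r)^{\gamma_1}G(h;x,r)\qquad(0<\rho\le r).
\]
\end{lemma}
\begin{proof}
Call a level $k$ admissible for $\rho\le r$ if $k\ge0$ or $\rho\le d_D(x)$. In that case, truncated powers of $(h-k)^+$ times cut-off functions supported in $B(x,\rho)$ are test functions. So Caccioppoli's inequality holds, and Moser's iteration \cite[Section~8.6]{GT}, based on \eqref{eq:sobolev} for some $t>2$, gives
\begin{equation}\label{eq:moser}
 G((h-k)^+;x,\rho/2)+\sup_{\Omega(x,\rho/2)}(h-k)^+\le C\rho^{-N/2}\|(h-k)^+\|_{L^2(\Omega(x,\rho))}.
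\end{equation}
Let $I(\rho)$ be the smallest closed interval that contains the essential range of $h$ on $\Omega(x,\rho)$ and, if $d_D(x)<\rho$, the number $0$. Let $\omega(\rho)$ be its length. Applying \eqref{eq:moser} to $\pm h$ with $k=\pm m(h;x,\rho)$ and using Lemma~\ref{lem:tele}(iii), we get
\[
 G(h;x,\rho/2)\le C\omega(\rho),\qquad\omega(\rho/2)\le CG(h;x,\lambda\rho)\qquad(\lambda\rho\le r).
\]
It therefore suffices to find $\eps>0$ such that
\begin{equation}\label{eq:osc}
 \omega(\rho/2)\le(1-\eps/2)\,\omega(2\lambda\rho)\qquad\text{if }4\lambda\rho\le r\text{ and }d_D(x)\notin[\rho,2\lambda\rho).
\end{equation}
Indeed, along a sequence of radii with ratio $4\lambda$ the last condition excludes at most one step.

Let $M$ be the right end point, $\overline m$ the midpoint and $\omega>0$ the length of $I(2\lambda\rho)$. Replacing $h$ by $-h$ if necessary, we may assume $m(h;x,\rho)\le\overline m$. Then all levels $k\ge\overline m$ are admissible for $2\lambda\rho$. Let $\eps<\frac14$, let $\eta$ be a cut-off function for $B(x,\lambda\rho)$ in $B(x,2\lambda\rho)$, and put
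\[
 P=M-h+\eps\omega,\qquad w=\log^+\bigl(\omega/(2P)\bigr).
\]
Testing with $\eta^2(1/P-2/\omega)^+$ gives $\int\eta^2|\nabla w|^2\le C\rho^{N-2}$. Since $w=0$ where $h\le\overline m$, we may take $m(\eta w;x,\rho)=0$, and Lemma~\ref{lem:tele}(iii) yields $\int_{\Omega(x,\rho)}w^2\le C\rho^N$. Where $h>k:=M-\eps\omega$ we have $w\ge\log(1/(4\eps))$. So by \eqref{eq:moser}
\[
 \sup_{\Omega(x,\rho/2)}(h-k)^+\le\frac{C\eps\omega}{\log(1/(4\eps))}.
\]
For small $\eps$ this is at most $\eps\omega/2$, which proves \eqref{eq:osc}.
\end{proof}

Put $\tau=\min\{1,s+2-N\}$ and $\gamma_0=\min\{\gamma_1,\tau\}$. In the next proposition functions may be complex valued, and medians are taken of real and imaginary parts separately.

\begin{proposition}\label{prop:local}
Let $0<\gamma<\gamma_0$, $x\in\Oc$, $R\le r_0$ and $|z|\le R^{-2}$. Let $u\in H^1_D(\Omega)$ satisfy $\fa(u,v)+z\int_\Omega uv=\ell(v)$ for all $v\in H^1_D(\Omega)$, where
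\begin{equation}\label{eq:data}
 |\ell(v)|\le F\,(r/R)^\gamma r^{N/2-1}\|\nabla v\|_2\qquad(v\in H(x,r),\ r\le R).
\end{equation}
Put $K=F+G(u;x,R)+R^{-N/2}\|u\|_{L^2(\Omega(x,R))}$. Then
\[
 (R/r)^\gamma G(u;x,r)+|m(u;x,r)|\le CK\qquad(r\le R),
\]
with $C$ independent of $x$, $R$ and $z$.
\end{proposition}
\begin{proof}
Let $\Theta(r)=\sup_{r\le\rho\le R}(R/\rho)^\gamma G(u;x,\rho)$. Summing Lemma~\ref{lem:tele}(i) over the dyadic radii between $r$ and $R/\lambda$ and using \eqref{eq:median}, we see that
\[
 |m(u;x,r)|\le C(K+\Theta(r)).
\]
So it suffices to bound $\Theta$.

Let $2\lambda r\le R$. By Lemma~\ref{lem:tele}, the $L^2$-norms of $u$ on $B(x,2r)$ with respect to Lebesgue measure and to $\sigma$ are at most $Cr^{N/2}(K+\Theta(r))$ and $Cr^{s/2}(K+\Theta(r))$, respectively. Together with \eqref{eq:sobolev} this gives, for $v\in H(x,r)$,
\[
 |\fa_0(u,v)|\le Cr^{N/2-1}\|\nabla v\|_2\,\Xi,\qquad\Xi=(r/R)^\gamma F+(r/R)^\tau(K+\Theta(r)).
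\]
Let $w\in H(x,r)$ solve $\fa_0(w,v)=\fa_0(u,v)$ for all $v\in H(x,r)$. Then $G(w;x,r)\le C\Xi$, and Lemma~\ref{lem:decay} applies to the real and imaginary parts of $u-w$. For $\theta\in(0,1)$ we obtain
\[
 \Bigl(\frac R{\theta r}\Bigr)^\gamma G(u;x,\theta r)\le C\theta^{\gamma_1-\gamma}\Theta(r)+C_\theta\bigl(K+(r/R)^{\tau-\gamma}\Theta(r)\bigr).
\]
Choose first $\theta$ and then $\eps$ so small that the right-hand side is at most $\frac12\Theta(r)+CK$ for $r\le\eps R$. Since $\Theta(\theta\eps R)\le CK$ and $\Theta$ is finite and non-increasing, it follows that $\Theta(r)\le\max\{CK,\frac12\Theta(r)+CK\}$ for all $r\le R$.
\end{proof}

\begin{theorem}\label{thm:holder}
Assume $(\mathrm V)$ and $(\mathrm P_2)$, and let $0<\gamma<\gamma_0$. If the norms in
\[
 F:=\|f_0\|_{L^{N/(2-\gamma)}(\Omega)}+\|f\|_{L^{N/(1-\gamma)}(\Omega)}+\|g\|_{L^{s/(s+2-N-\gamma)}(\sigma)}
\]
are finite, then every solution of \eqref{eq:weak} belongs to $\mathrm C^{0,\gamma}_D(\Oc)$, and
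\[
 \|u\|_{\mathrm C^{0,\gamma}(\Oc)}\le C\bigl(\|u\|_{L^2(\Omega)}+F\bigr).
\]
\end{theorem}
\begin{proof}
The exponents dual to those of $f_0$ and $g$ are $N/(N-2+\gamma)$ and $s/(N-2+\gamma)$, and both are admissible in \eqref{eq:sobolev}. So the right-hand side of \eqref{eq:weak} has norm at most $CF$ on $H^1_D(\Omega)$, and it satisfies \eqref{eq:data} for every $x$, with $R=r_0$ and $CF$ in place of $F$. By G\aa rding's inequality, $\|\nabla u\|_2\le C(\|u\|_2+F)$. Now Proposition~\ref{prop:local} with $z=0$ and parts (i) and (ii) of Lemma~\ref{lem:tele} give the claim. The function vanishes on $D$ because $m(u;x,r)=0$ for $r>d_D(x)$.
\end{proof}

\subsection{The converse}
We now drop all geometric assumptions on $\Omega$. Let $A_0$ be the operator on $L^2(\Omega)$ associated with $\fa_0$. The operators $(1+tA_0)^{-1}$, $t>0$, are positive and contractive in every $L^q$-norm \cite[Chapter~4]{Ouh}. For $\gamma\in(0,1)$ we consider the condition
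\begin{enumerate}
\item[$(\mathrm H_\gamma)$] $(1+A_0)^{-1}$ maps $L^\infty(\Omega)$ into $\mathrm C^{0,\gamma}_D(\Oc)$, and
\[
 \|(1+A_0)^{-1}f\|_{\mathrm C^{0,\gamma}(\Oc)}\le C\|f\|_{L^{N/(2-\gamma)}(\Omega)}.
\]
\end{enumerate}
The exponent $q=N/(2-\gamma)$ is the one in the embedding $W^{2,q}(\R^N)\subset\mathrm C^{0,\gamma}(\R^N)$.

We will use the customary exponential weights. Suppose that $\fa$ is continuous and satisfies G\aa rding's inequality, which for $\fa=\fa_0$ is true on every domain. Then there are $\omega\ge1$ and $\eps>0$ such that for $\Real z\ge\omega$, $\phi=\eps|z|^{1/2}|\cdot-x|$, $u\in H^1_D(\Omega)$ and $v=\e^{-\phi}u$ we have
\begin{equation}\label{eq:weight}
 \|\nabla v\|_2^2+|z|\,\|v\|_2^2\le C\Bigl|\fa(u,\e^{-2\phi}\overline u)+z\int_\Omega\e^{-2\phi}|u|^2\Bigr|.
\end{equation}
For $\phi=0$ this expresses that the form is sectorial. The weight changes the form by at most $C\eps$ times the left-hand side.

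\begin{lemma}\label{lem:approx}
Let $u\in H^1_D(\Omega)$ with $0\le u\le1$, let $r\le\rho\le\omega^{-1/2}$ and $K\ge1$. Let $\eta$ be a cut-off function for $B(x,K\rho)$ in $B(x,2K\rho)$ with $0\le\eta\le1$ and $|\nabla\eta|\le C/(K\rho)$. Then $w=(1+\rho^2A_0)^{-1}(\eta u)$ satisfies
\[
 r^{-N}\int_{\Omega(x,r)}|w-u|^2\le C(\rho/r)^NK^{N-2}\bigl(G(u;x,2K\rho)^2+\e^{-2\eps K}\bigr).
\]
\end{lemma}
\begin{proof}
The function $y=w-\eta u$ satisfies $\fa_0(y,v)+\rho^{-2}\int_\Omega yv=-\fa_0(\eta u,v)$. So \eqref{eq:weight} with $z=\rho^{-2}$ gives $\|\e^{-\phi}y\|_2\le C\rho\|\e^{-\phi}\nabla(\eta u)\|_2$. It remains to note that $\phi\le\eps$ on $B(x,r)$ and $\phi\ge\eps K$ where $\nabla\eta\ne0$.
\end{proof}

\begin{proposition}\label{prop:converse}
If $(\mathrm H_\gamma)$ holds for some $\gamma\in(0,1)$, then $(\mathrm V)$ and $(\mathrm P_2)$ hold.
\end{proposition}
\begin{proof}
Let $q=N/(2-\gamma)$. Take $x$, $r$, $r_1$, $r_2$ and $v$ as in Lemma~\ref{lem:volume} and its proof, and write $\mu=|\Omega(x,r)|$. The function
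\[
 f=\setone_{\Omega(x,r_2)}-\tfrac12\setone_{\Omega(x,r)\setminus\Omega(x,r_1)}
\]
has integral zero. Hence $u=(1+A_0)^{-1}f$ satisfies
\[
 \|u\|_{H^1}^2\le C\int_\Omega fu\le Cr^\gamma\|f\|_q\|f\|_1\le Cr^\gamma\mu^{1+1/q}.
\]
Therefore
\[
 \frac\mu4=\int_\Omega fv\le C\|u\|_{H^1}\|v\|_{H^1}\le C\frac{r^{\gamma/2}\mu^{1+1/(2q)}}{r_1-r_2}.
\]
This is \eqref{eq:halving} with $\theta=1/(2q)$, so $(\mathrm V)$ holds.

By Lemma~\ref{lem:tele} it remains to prove $(\mathrm S_2)$ for $H^1_D(\Omega)$. Let $u$ be $\kappa$-split at $(x,r)$; we may assume $0\le u\le1$. For a large $K$ and small $r$ put $\rho=K^{3/\gamma}r$, and define $w$ as in Lemma~\ref{lem:approx}. The bounded function $(1+A_0)w=w+\rho^{-2}(\eta u-w)$ has $L^q$-norm at most $C\rho^{-2}(K\rho)^{2-\gamma}$. By $(\mathrm H_\gamma)$, the oscillation of $w$ on $\Oc\cap B(x,r)$ is at most $C(r/\rho)^\gamma K^2=C/K$. Fix $K$ so large that this is less than $\frac12$, and that the term with $\e^{-2\eps K}$ in Lemma~\ref{lem:approx} contributes less than $\kappa/32$.

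If $G(u;x,2K\rho)$ were below a suitable $\delta>0$, we would have $\int_{\Omega(x,r)}|w-u|^2<\kappa r^N/16$. Then $w>\frac34$ at some point of $\Omega(x,r)$. Also, $w<\frac14$ at some point of $\Omega(x,r)$ or of $D\cap B(x,r)$. This contradicts the bound on the oscillation.
\end{proof}

We have arrived at the main result. Recall that the only hypothesis on the bounded domain $\Omega$ and the set $D$ is \eqref{eq:fat}, which is void for $D=\emptyset$.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}[(i)]
\item $(\mathrm E_p)$ holds for every $p\in[2,N]$.
\item $(\mathrm E_p)$ holds for every $p\in[2,\infty)$.
\item $(\mathrm V)$ and $(\mathrm P_2)$ hold.
\item For all $L$, $\sigma$ and $\beta$ the form $\fa$ is well defined, and there is $\gamma_0>0$ such that the conclusion of Theorem~\ref{thm:holder} holds for $0<\gamma<\gamma_0$.
\item $(\mathrm H_\gamma)$ holds for one matrix $a$ and one $\gamma\in(0,1)$.
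\end{enumerate}
\end{theorem}
\begin{proof}
The first three assertions are equivalent by Theorem~\ref{thm:geometry}, and they imply (iv) by Theorem~\ref{thm:holder}. Assume (iv), and let $u=(1+A_0)^{-1}f$ for a bounded $f$. Then $\|u\|_1\le\|f\|_1$, so $\|u\|_2^2\le\|f\|_1\|u\|_\infty$, and the term $\|u\|_2$ in the estimate can be absorbed. This gives (v). Finally, (v) implies (iii) by Proposition~\ref{prop:converse}.
\end{proof}

The whole interval of exponents is needed in (i), even if one only asks for continuity.

\begin{example}\label{ex:sharp}
Let $N\ge3$, $D=\emptyset$ and $q\in(2,N]$. There is a bounded domain that satisfies $(\mathrm E_p)$ for every $p\in(1,\infty)\setminus\{q\}$, and on which the solution of $u-\Delta u=\sgn x_N$ with Neumann boundary conditions has no continuous extension to $\Oc$.
\end{example}
\begin{proof}
We identify $\R^{N-1}$ with $\R^{N-1}\times\{0\}$ and write $B'$ for balls in this hyperplane. If $q<N$, let $Z\subset B'(0,\frac14)$ be a compact Ahlfors regular set of dimension $N-q$ that contains $0$. If $q=N$, let $Z=\{0\}\cup\{2^{-k}e_1:k\ge3\}$. For a small $\eps>0$ put
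\begin{gather*}
 O=\bigcup_{z\in Z\setminus\{0\}}B'(z,\eps|z|^2),\qquad\psi=\dist(\cdot,O),\\
 \Omega^\pm=\{(y,t):|y|<1,\ \psi(y)<\pm t<2\},\qquad\Omega=\Omega^+\cup O\cup\Omega^-.
\end{gather*}
The sets $\Omega^\pm$ are bi-Lipschitz images of a cylinder, uniformly in $\eps$.

\emph{Extension.} Let $u\in W^{1,p}(\Omega)$, $p\ne q$. Let $u^\pm\in W^{1,p}(\R^N)$ be compactly supported extensions of $u|_{\Omega^\pm}$. Then $w=u^+-u^-$ has trace zero on $O$. We claim that $w/\dist(\cdot,O)\in L^p(\R^N)$.

Let $\rho=\dist(x,O)>0$. A nearest point to $x$ in $\overline O$ lies in a closed disc of radius $\eps|z|^2$ about some $z\in Z$. If $\rho\le\eps|z|^2$, then $O\cap B(x,2\rho)$ contains a disc of radius $\rho/2$, and so $|w(x)|\le C\rho\,\mathcal M|\nabla w|(x)$ at Lebesgue points. Otherwise $\dist(x,Z)\le2\rho$. It therefore suffices to show $w/\dist(\cdot,Z)\in L^p(\R^N)$, which is Hardy's inequality. For $p<q$ it holds for all Sobolev functions, because $Z$ has Assouad dimension $N-q<N-p$, see \cite{Leh}. For $p>q$ it holds because $Z$ is locally uniformly $p$-fat and $w$ vanishes quasi-everywhere on $Z$, see \cite{Lew}.

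Let $\theta(y,t)$ equal $1$ for $t\ge\psi(y)$, $0$ for $t\le-\psi(y)$, and $(t+\psi(y))/(2\psi(y))$ in between. Off $\overline O$ this function is locally Lipschitz with $|\nabla\theta|\le C/\dist(\cdot,O)$. By the claim, $u^-+\theta w$ belongs to $W^{1,p}(\R^N)$, and it extends $u$.

\emph{Discontinuity.} Let $Z_k$ be the part of $Z$ where $2^{-k-1}<|z|\le2^{-k}$. The discs with centers in $Z_k$ can be covered by at most $C(\eps2^{-k})^{q-N}$ balls of radius $2\eps4^{-k}$ with centers in $Z_k$. Enumerate all these balls as $B_j=B(z_j,\rho_j)$. Then $\rho_j\le|z_j|/2$ and
\[
 \sum_j(\rho_j/|z_j|)^{N-2}\le C\sum_k(\eps2^{-k})^{q-2}\le C\eps^{q-2}.
\]
The Neumann function of $1-\Delta$ on $\Omega^+$ is comparable to $|x-y|^{2-N}$, uniformly in $\eps$; this follows by integrating the two-sided Gaussian bounds for the heat kernel \cite{Stu}. Let $h_j\in H^1(\Omega^+)$ be the Neumann potential of $C\rho_j^{-2}\setone_{B_j}$, with $C$ so large that $h_j\ge1$ on $B_j\cap\Omega^+$. The mean of $|\cdot-y|^{2-N}$ over $B(0,r)$ is at most $|y|^{2-N}$. So for small $r$ the mean of $h_j$ over $\Omega^+\cap B(0,r)$ is at most $C(\rho_j/|z_j|)^{N-2}$. Fix $\eps$ such that the sum of these bounds is at most $\frac12$.

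Let $u_n$ be the orthogonal projection in $H^1(\Omega^+)$ of the constant $1$ onto the subspace of functions with trace zero on $O\cap(B_1\cup\dots\cup B_n)$. The function $v=(1-u_n-h_1-\dots-h_n)^+$ lies in that subspace. In the scalar product of $H^1(\Omega^+)$ we have $(1-u_n,v)=0$ and $(h_j,v)\ge0$, whence $v=0$. The $u_n$ converge to the projection $u$ of $1$ onto the functions with trace zero on $O$. Thus $u\ge1-\sum_jh_j$. The odd extension of $u$ belongs to $H^1(\Omega)$ and solves $u-\Delta u=\sgn x_N$ with Neumann boundary conditions. For all small $r$, its mean is at least $\frac12$ over $\Omega^+\cap B(0,r)$ and at most $-\frac12$ over $\Omega^-\cap B(0,r)$.
\end{proof}

\begin{remark}
The first half of this proof also works for $q\in(1,2)$. It then produces domains to which Theorem~\ref{thm:main} applies and which are not locally uniform: the two halves communicate within $B(0,r)$ only through openings of inradius at most $Cr^2$.
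\end{remark}

\section{Parabolic Problems}\label{sec:parabolic}
\subsection{Spaces of continuous functions}
Assume that the equivalent conditions of Theorem~\ref{thm:main} hold. Let $A$ be the operator on $L^2(\Omega)$ associated with $\fa$. Then $-A$ generates a holomorphic semigroup $(T(t))_{t\ge0}$, which is positive because $\fa(u^+,u^-)=0$, see \cite[Theorem~2.6]{Ouh}. We write $\mathrm C_D(\Oc)$ for the space of continuous functions on $\Oc$ that vanish on $D$.

\begin{theorem}\label{thm:semigroup}
The semigroup $(T(t))_{t\ge0}$ leaves $\mathrm C_D(\Oc)$ invariant and acts there as a positive, compact, holomorphic $\mathrm C_0$-semigroup.
\end{theorem}
\begin{proof}
Fix $\gamma\in(0,\gamma_0)$. Let $\Real z\ge\max\{\omega,r_0^{-2}\}$ and $R=|z|^{-1/2}$. We first show that in the situation of Proposition~\ref{prop:local}
\begin{equation}\label{eq:sup}
 \|u\|_\infty\le CF\qquad\text{if \eqref{eq:data} holds at every point of }\Oc.
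\end{equation}
Fix $x$, and let $\phi$ and $v=\e^{-\phi}u$ be as in \eqref{eq:weight}. Take a partition of unity on $\Oc$ subordinate to balls $B(x_i,R)$, $x_i\in\Oc$, of bounded overlap, with gradients bounded by $C/R$. Since $\sum_i\e^{-\phi(x_i)}\le C$, \eqref{eq:data} gives
\[
 |\ell(\e^{-\phi}\overline v)|\le CFR^{N/2-1}\bigl(\|\nabla v\|_2+R^{-1}\|v\|_2\bigr).
\]
By \eqref{eq:weight}, the last bracket is at most $CFR^{N/2-1}$. So $K\le CF$ in Proposition~\ref{prop:local}, and \eqref{eq:sup} follows.

For bounded $f$, the functional $\ell(v)=\int_\Omega fv$ satisfies \eqref{eq:data} with $F=CR^2\|f\|_\infty$, by \eqref{eq:sobolev}. Hence
\[
 \|(z+A)^{-1}f\|_\infty\le C|z|^{-1}\|f\|_\infty.
\]
By Theorem~\ref{thm:holder}, applied to real and imaginary parts, $(z+A)^{-1}$ maps $L^\infty(\Omega)$ boundedly into $\mathrm C^{0,\gamma}_D(\Oc)$.

For $f\in\Lip_D$, the function $u=z(z+A)^{-1}f-f$ corresponds to $\ell=-\fa(f,\cdot)$, which satisfies \eqref{eq:data} with $F=C_fR^\gamma$. So $u\to0$ uniformly as $z\to\infty$, and the part of $A$ in $\mathrm C_D(\Oc)$ is densely defined. By \cite[Corollary~3.7.17]{ABHN}, its negative generates a holomorphic $\mathrm C_0$-semigroup. This semigroup is the restriction of $T$, since the resolvents agree. It is compact because it is holomorphic and has compact resolvent.
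\end{proof}

\subsection{Gaussian estimates}
We finish with the pure Neumann problem. Let $\Omega$ be an arbitrary bounded domain.

\begin{theorem}\label{thm:gauss}
Let $D=\emptyset$ and let $a$ be symmetric. Then $\Omega$ is a $W^{1,p}$-extension domain for every $p\in[2,N]$ if and only if $\e^{-tA_0}$ has a kernel $k$ such that
\[
 C^{-1}t^{-N/2}\e^{-C|x-y|^2/t}\le k(t,x,y)\le Ct^{-N/2}\e^{-|x-y|^2/(Ct)}
\]
for $0<t\le1$ and almost all $x,y\in\Omega$.
\end{theorem}
\begin{proof}
Assume the extension property, so that $(\mathrm V)$ and $(\mathrm P_2)$ hold. Since Lipschitz functions are dense in $H^1(\Omega)$, $\fa_0$ is a regular, strongly local Dirichlet form on the compact space $\Oc$, equipped with Lebesgue measure on $\Omega$. By Lemma~\ref{lem:tele} and connectedness, a function in $H^1(\Omega)$ with $|\nabla u|\le1$ is $C$-Lipschitz. So the intrinsic distance of the form is comparable to the Euclidean one. The measure is doubling, and the weak $L^2$-Poincar\'e inequality holds on small balls and hence on all balls. For a regular, strongly local Dirichlet form whose intrinsic distance is complete and induces the topology, these two properties imply two-sided Gaussian bounds in terms of the intrinsic distance and the volume of balls of radius $\sqrt t$; see \cite{Stu} and \cite[Chapter~2]{GS}. By $(\mathrm V)$ these are the bounds we claim.

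Conversely, assume the bounds. Since $\e^{-tA_0}\setone=\setone$, the upper bound gives
\[
 1\le Ct^{-N/2}|\Omega(x,K\sqrt t)|+\tfrac12
\]
for a fixed large $K$, and $(\mathrm V)$ follows. Now let $u\in H^1(\Omega)$ with $0\le u\le1$ be $\kappa$-split at $(x,r)$, where $r$ is small. Define $w$ as in Lemma~\ref{lem:approx} with $\rho=r$. By the lower bound,
\[
 w\ge\int_{1/2}^1\e^{-t}\,\e^{-tr^2A_0}(\eta u)\dx t\ge C^{-1}\kappa\qquad\text{on }\Omega(x,r),
\]
with $C$ independent of the parameter $K$ in that lemma. As $u=0$ on a subset of $\Omega(x,r)$ of measure at least $\kappa r^N$, we obtain
\[
 C^{-1}\kappa^3\le K^{N-2}\bigl(G(u;x,2Kr)^2+\e^{-2\eps K}\bigr).
\]
For large $K$ this is $(\mathrm S_2)$ for the class $H^1(\Omega)$. Lemma~\ref{lem:tele} gives $(\mathrm P_2)$, and Theorem~\ref{thm:main} completes the proof.
\end{proof}

\end{document}
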